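# THE EXACT MODULUS OF CONTINUITY OF THE A.C.I.M. IN A FAMILY OF UNIMODAL MAPS.

Claude

*Autonomous unpublished manuscript*

> **Abstract.** Let $R(t)$ be the average of a Lipschitz observable for the absolutely continuous invariant measure of a smooth unimodal map $f_t$. For Collet–Eckmann maps with polynomial recurrence we expand the invariant density to all orders along the critical orbit. We then show that, up to an almost Lipschitz error, $R$ varies as if only the first square root spike had been moved. It follows that at almost every stochastic parameter of the quadratic family the modulus of continuity of $R$, in the sense of Whitney, is exactly
> $$\delta^{1/2}\,2^{\log^*(1/\delta)-\log^*\log^*(1/\delta)},$$
> unless the observable is cohomologous to a constant. Apart from this exception, $R$ is not differentiable, and not even $\frac12$-Hölder, on any parameter set of positive measure.

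## 0 Introduction.

Let $(f_t)$ be a family of smooth unimodal maps. When $f_t$ has an absolutely continuous invariant measure (a.c.i.m.) $\rho_t(x)\,dx$, put $R(t)=\int A\rho_t$ for an observable $A$. In a transversal family the parameters concerned contain no interval, and Ruelle [14] proposed to look for a derivative of $R$ in the sense of Whitney.

In [15] he proved that, for analytic Misiurewicz maps, $\rho$ is a sum of square root spikes along the critical orbit and a continuous background, and that $R$ is differentiable along a topological conjugacy class. For transversal families he suggested, without proof, a Hölder exponent $\frac12$ and no more. Baladi and Smania [4] extended his two theorems to slowly recurrent maps.

The best transversal results known to us are those of Baladi, Benedicks and Schnellmann [3] (see also the survey [2]). For almost every transversal Collet–Eckmann parameter $t_0$ they prove
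$$|R(t)-R(t_0)|\le C|t-t_0|^{1/2}\,\big|\log|t-t_0|\big|^{b},\qquad b>4,$$
on a set having $t_0$ as a density point. They prove a lower bound $C^{-1}|t-t_0|^{1/2}$ when the critical orbit of $f_{t_0}$ is finite, for one observable and along one sequence of parameters. They ask whether the logarithm can be removed, and conjecture a lower bound for more generic $t_0$. Related work treats fractional susceptibility functions [5], [16], and piecewise expanding maps [8].

We settle both points for almost every parameter. Let $\log^*x$ be the number of times that $\log$ must be applied to $x$ to reach a number $\le1$, and put
$$\Omega(\delta)=2^{\log^*(1/\delta)-\log^*\log^*(1/\delta)}.$$
This function increases to infinity as $\delta\to0$, more slowly than any iterated logarithm. Theorem 8 says that $\delta^{1/2}\Omega(\delta)$ is the exact modulus of continuity of $R$, unless $A$ is cohomologous to a constant. So the logarithmic factor of [3] can be replaced by $\Omega$, and by nothing of smaller order.

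For the quadratic family the result holds at almost every parameter with an a.c.i.m. (Corollary 13). For instance $t\mapsto\int x\rho_t(x)\,dx$ is not $\frac12$-Hölder on any set of positive measure. Differentiability also fails along curves that are merely tangent to a conjugacy class, which answers a question of [4] (Section 14).

The proof has three parts. Theorem 4 expands $\rho$ to all orders, with uniform bounds. [The orders $0$ and $1$ are in [15] for Misiurewicz maps, and a closely related representation is in [18], [4]. The general order was proposed in Remark 16(a) of [15].] Theorem 7 reduces $R$ near $t_0$ to a function $W$ defined by the single map $f_{t_0}$. Sections 9–12 find the modulus of continuity of $W$.

The factor $\Omega$ arises because each close return of the critical orbit compresses a range of logarithmic scales by a factor 2. Returns that can be chained in this way occur at times growing like a tower of exponentials, as in the principal nest studied by Avila and Moreira [1].

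## 1 Setup.

Let $I$ be a compact interval with $0$ in its interior. We consider maps $f_t=H_t\circ f_*$ of $I$, with $t$ in a compact interval. Here $f_*$ is $C^\infty$, its only critical point is $0$, and $f_*''(0)<0$. The $H_t$ are increasing diffeomorphisms of $\mathbf R$, and are $C^\infty$ in $(t,x)$. [Perturbations of this form are used in [15] and [3].]

For $f=f_t$ let $\mathcal L$ be the transfer operator, and write
$$c_n=f^n0,\qquad D_n=(f^n)'(c_1),\qquad \sigma_k=-\operatorname{sgn}D_{k-1}.$$
We assume for every $t$ that the Schwarzian derivative $Sf$ is negative, that $fI\subset\operatorname{int}I$, that $c_2<0<c_1$, and that $f^2I=[c_2,c_1]$. The last interval is the *core*.

For $\Gamma\ge2$, let $\mathcal G_\Gamma$ be the set of $t$ for which the following hold for all $n\ge1$.

(a) $|D_n|\ge\Gamma^{-1}e^{n/\Gamma}$ and $|c_n|\ge(2n)^{-\Gamma}$.

(b) If $T\subset I$ is an interval and $|f^nT|<1/\Gamma$, then $|T|\le\Gamma e^{-n/\Gamma}$.

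(c) There is an invariant probability density $\rho$ with $\|\rho\|_{3/2}\le\Gamma$, and $\rho\ge1/\Gamma$ on the core.

(d) $\|\mathcal L^n(h\rho)-\rho\int h\rho\|_1\le\Gamma e^{-n/\Gamma}\|h\|_{\rm Lip}$, where $\|h\|_{\rm Lip}=\sup|h|+\operatorname{Lip}h$.

These conditions pass to limits in $t$ (take a weak limit of the densities), so $\mathcal G_\Gamma$ is compact. Put $\mathcal G=\bigcup_\Gamma\mathcal G_\Gamma$.

*If $f_t$ satisfies (a) for some $\Gamma$ and is topologically mixing on its core, then $t\in\mathcal G$.* Indeed, (b) and (d) on the core follow from Corollary A of [13] (see also [6], [18], [11]). Property (b) extends to $I$ because $|T|\le C|f^2T|^{1/4}$. The $L^{3/2}$ bound is in [12]. [For the lower bound in (c), note that the expansion in Theorem 4 uses only (a), (b) and the $L^{3/2}$ bound. It shows that $\rho$ is bounded below on some interval, and an iterate of $f$ maps that interval onto the core.]

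Fix $r_0>0$ such that the $4r_0$-neighborhood of each $f_tI$ lies in $I$. Fix a smooth even function $\chi\ge0$, supported in $[-r_0,r_0]$ and equal to 1 near $0$. For $\sigma=\pm$, the *spike* at $u$ is
$$\psi_u^\sigma(x)=\chi(x-u)\,\big(\sigma(x-u)\big)_+^{-1/2}.$$

From now on $f=f_{t_0}$ with $t_0\in\mathcal G_\Gamma$. Constants $C>0$ and $\theta\in(0,1)$ may change from line to line. Unless otherwise stated, they depend only on the family, $\chi$, $\Gamma$, and the orders of differentiation involved. When a large integer $N$ is given, $X\preceq Y$ means $|X|\le N^CY$. We write $B(x,r)=(x-r,x+r)$, and $2B$ for the interval concentric with $B$ and twice as long.

An interval of length $\epsilon$ stays shorter than $1/\Gamma$ during $C^{-1}\log(1/\epsilon)-C$ iterations. Hence (b) gives, for all $T$ and $n$,
$$|T|\le C|f^nT|^{1/C}.\tag{1}$$

## 2 Lemma (inverse branches along the critical orbit).

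*There is $C_0\ge\Gamma+3$ such that the following holds for large $N$ and $1\le k\le2N$. The map $f^{k-1}$ has an inverse branch $\varphi_k$ on $B(c_k,N^{-C_0})$ with $\varphi_kc_k=c_1$. For $0\le j<k$, the map $f^j\varphi_k$ has distortion at most 2 and takes its values in $B(c_{j+1},|c_{j+1}|/2)$. Furthermore $|D_j|\le N^{C_0}|D_{k-1}|$.*

By (1), if $C_0$ is large, all pullbacks of $B(c_k,N^{-C_0})$ have length at most $N^{-\Gamma-3}$. By (a), the pullback containing $c_j$ is small compared with $|c_j|$, and $\log|f'|$ varies on it by at most $CN^{-3}$. Summing over $j$ gives the distortion bound. The last inequality follows because $f^j\varphi_k$ has derivative $D_j/D_{k-1}$ at $c_k$ and an image of length at most 1. ∎

## 3 Lemma (Koebe estimates of all orders).

*If $\varphi$ is an inverse branch of $f^n$ defined on $2B$, then on $B$ its distortion is at most $C$, and $|\varphi^{(m)}|\le C|B|^{1-m}|\varphi'|$ for each $m\ge1$.*

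Since $S\varphi\ge0$, the positive function $|\varphi'|^{-1/2}$ is concave on $2B$. This gives the distortion bound and the case $m=2$, even on $\frac32B$. As $S\varphi\le(\varphi''/\varphi')'$, it also gives $\int_BS\varphi\le C/|B|$. With $\xi_j=f^{n-j}\varphi$ we have
$$S\varphi=\sum_{j=1}^nb(\xi_j)\,(\xi_j'/\xi_j)^2,$$
where $b(x)=-x^2Sf(x)$ is smooth and positive on $I$.

On $\frac32B$ the map $\xi_j$ has bounded distortion and does not vanish. So on $B$ the function $|\xi_j'/\xi_j|$ is at most $C/|B|$, and varies by a bounded factor. Therefore $\sum_j\sup_B(\xi_j'/\xi_j)^2\le C|B|^{-2}$.

Suppose the lemma known up to order $m+2$ for all branches. Differentiating the sum $m$ times gives $|(S\varphi)^{(m)}|\le C|B|^{-m-2}$, and this yields the order $m+3$. ∎

## 4 Theorem (structure of the density).

*For each integer $r\ge0$,*
$$\rho(x)=\phi_r(x)+\sum_{k\ge1}\sum_{j=0}^ra_{kj}\,|x-c_k|^j\,\psi_{c_k}^{\sigma_k}(x),\qquad\|\phi_r\|_{C^r(\mathbf R)}\le C,\qquad|a_{kj}|\le C\theta^k.$$
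*The limit $\rho(0)=\lim_{\epsilon\to0}\frac1{2\epsilon}\int_{-\epsilon}^\epsilon\rho$ exists and lies in $[1/\Gamma,C]$, and*
$$a_{k0}=\kappa|D_{k-1}|^{-1/2},\qquad\kappa=\rho(0)\,|\tfrac12f''(0)|^{-1/2}.$$

We shall use the interpolation inequality on an interval $B$:
$$\|h\|_{C^l}\le C|B|^{-C}\,\|h\|_1^{s}\,\|h\|_{C^m}^{1-s},\qquad s=\frac{m-l}{m+1},\quad l<m.\tag{2}$$
Here $C^m$ is a Hölder space if $m$ is not an integer.

(Local decomposition)

Let $N$ be large and $|B|\le N^{-C_0}/2$. When $c_k\in2B$, let $Z_k$ be the component of $f^{-k}(2B)$ containing $0$. We claim that on $B$
$$\rho=\rho_B+\sum_{k\le N,\ c_k\in2B}\mathcal L^k(\rho1_{Z_k})+O_{L^1}(\theta^N),\qquad\|\rho_B\|_{C^m(B)}\le C|B|^{-m-1}\ \text{ for all }m.\tag{3}$$

Only pullbacks of $2B$ that meet the core carry mass, and by (1) these avoid $\partial I$. Consider a chain of such pullbacks, of orders $1,\dots,n$. Either none contains $0$, and the last is mapped diffeomorphically onto $2B$; or there is a first one containing $0$, which is some $Z_k$. Let $G_n$ be the union of the pullbacks of order $n$ of the first kind. By invariance, on $2B$,
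$$\rho=\mathcal L^n(\rho1_{G_n})+\sum_{k\le n}{}'\ \mathcal L^k(\rho1_{Z_k}),$$
where the sum is over the $k$ that occur in the second alternative. By Lemma 2, these include every $k\le N$ with $c_k\in2B$. The terms with $k>N$ have total mass at most $\sum\Gamma|Z_k|^{1/3}\le C\theta^N$, by (b) and (c).

As $n\to\infty$ the first term decreases to a limit $\rho_B$. If we replace $\rho$ by its mean on each component of $G_n$, the $L^1$ error tends to $0$, because these components shrink. So $\rho_B$ is an $L^1$ limit of sums $\sum a_\varphi|\varphi'|$ over inverse branches on $2B$, with $a_\varphi\ge0$ and total mass at most 1. Lemma 3 now gives (3).

(The jet at the critical point)

For $B_N=B(0,N^{-C_0}/4)$ the sum in (3) is empty. Writing $\rho_N=\rho_{B_N}$, we get
$$\|\rho-\rho_N\|_{L^1(B_N)}\le C\theta^N,\qquad\|\rho_N\|_{C^m(B_N)}\preceq1.\tag{4}$$
By (2), applied to $\rho_{N+1}-\rho_N$, each $\rho_N^{(m)}(0)$ converges exponentially fast to a limit bounded by $C$. Taking $N$ to be a large multiple of $\log(1/\epsilon)$ in (4) identifies $\lim\rho_N(0)$ with $\rho(0)$.

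(The spikes)

Now let $|B|=N^{-C}$, with $C$ so large that $2B$ is much shorter than $B_N$ and, by (1), each $Z_k\subset B_N$. In (3) we may then replace $\rho1_{Z_k}$ by $\rho_N1_{Z_k}$.

Write $f=c_1-z^2$ with $z$ a smooth increasing coordinate, and let $\tilde\rho$ be the density $\rho_N$ in this coordinate. The image of $\rho_N$ under $f$ is $\beta(c_1-x)\,(c_1-x)_+^{-1/2}$, where
$$\beta(y)=\tfrac12\big[\tilde\rho(\sqrt y)+\tilde\rho(-\sqrt y)\big].$$
This is smooth for $y\ge0$, with $\|\beta\|_{C^m}\le C\|\tilde\rho\|_{C^{2m}}$. Composing with $\varphi_k$ and using Lemma 3, we find on $B$
$$\mathcal L^k(\rho_N1_{Z_k})(x)=b_{kN}(y)\,y_+^{-1/2},\qquad y=\sigma_k(x-c_k),\qquad\|b_{kN}\|_{C^m}\preceq1.$$

The $j$-th Taylor coefficient $a_{kjN}$ of $b_{kN}$ at $0$ is a linear form in $\rho_N(0),\dots,\rho_N^{(2j)}(0)$. The coefficients of this form do not depend on $N$. They are at most $Ck^C|D_{k-1}|^{-1/2}$, by Lemmas 2 and 3 with $N$ comparable to $k$. So $a_{kjN}=a_{kj}+O(\theta^N)$ with $|a_{kj}|\le C\theta^k$, and $a_{k0}$ is as stated.

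Define $\phi_r$ by the formula in the theorem. Subtracting the Taylor polynomial of order $r$ from $b_{kN}$ leaves $y_+^{r+1/2}$ times a smooth function. Thus on each $B$, the function $\phi_r$ is within $C\theta^N$ in $L^1$ of a function of $C^{r+1/2}$ norm $\preceq1$. A partition of unity gives $\phi^{(N)}$ on $\mathbf R$ with
$$\|\phi_r-\phi^{(N)}\|_1\le C\theta^N,\qquad\|\phi^{(N)}\|_{C^{r+1/2}}\preceq1.$$
By (2), the differences $\phi^{(N+1)}-\phi^{(N)}$ are exponentially small in $C^r$. ∎

The case $r=1$ shows that
$$\rho=\phi+\kappa\sum_{k\ge1}|D_{k-1}|^{-1/2}\psi_{c_k}^{\sigma_k},\qquad\operatorname{Var}\phi\le C.\tag{5}$$

## 5 The functional $U$ and the function $W$.

For $h$ supported in $I$ let
$$\|h\|_*=\sup_{\epsilon>0}\epsilon^{-1/2}\|h(\cdot+\epsilon)-h\|_1.$$
We have $\|h\|_*\le C\operatorname{Var}h$ and $\|\psi_u^\sigma\|_*\le C$, hence $\|\rho\|_*\le C$ by (5). We claim that
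$$\Big\|\mathcal L^nh-\rho\int h\Big\|_1\le C\theta^n\|h\|_*.\tag{6}$$

[Let $\|h\|_*=1$ and let $\epsilon$ be small. Mollify $h$, cut it off near $\partial I$ and where $|(f^2)'|<\epsilon^C$, and apply $\mathcal L^2$. This gives $h_1$, supported in the core, with $\|\mathcal L^2h-h_1\|_1\le\epsilon$ and $\|h_1\|_{\rm Lip}\le\epsilon^{-C}$. Let $\rho_1$ be the maximum of $1/\Gamma$ and a mollification of $\rho$ at the scale of a high power of $\epsilon$. Then $\|h_1-(h_1/\rho_1)\rho\|_1\le\epsilon$ and $\|h_1/\rho_1\|_{\rm Lip}\le\epsilon^{-C}$. By (d), the left side of (6) is at most $C\epsilon+C\epsilon^{-C}e^{-n/\Gamma}$. It remains to choose $\epsilon=\theta^n$.]

Let $A$ be a function on $I$ with $\|A\|_{\rm Lip}\le1$. Put $R(t)=\int A\rho_t$ for $t\in\mathcal G$, and $\bar A=A-R(t_0)$. Define
$$U(h)=\sum_{n\ge0}\int h\cdot\bar A\circ f^n,\qquad W(u)=U(\psi_u^-),\qquad J=\sum_{n\ge0}\frac{v(c_n)}{D_n},$$
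where $v=\partial_tf_t|_{t=t_0}$. By (6), $|U(h)|\le C\|h\|_*$. The family is *transversal* at $t_0$ if $J\ne0$.

For any other parameter $t$ we write
$$\tau=t-t_0,\qquad g=f_t,\qquad e_j=g^j0,\qquad E_j=(g^j)'(e_1).$$
The next lemma is a standard comparison of phase and parameter (compare [17], [3]).

## 6 Lemma (shadowing).

*Put $C_1=C_0+\Gamma+3$. Let $N$ be large and $k\le N$, and suppose $|\tau D_j|\le N^{-C_1}$ for $0\le j<k$. Then for $1\le j\le k$,*
$$|e_j-c_j|\le C|\tau D_{j-1}|,\qquad E_j/D_j=1+O\big(N^{C_1-2}|\tau D_{j-1}|\big).$$

We have $e_{j+1}-c_{j+1}=f'(x_j)(e_j-c_j)+O(\tau)$ with $x_j$ between $c_j$ and $e_j$. Assume the first bound up to $j$. By (a) and Lemma 2,
$$\sum_{i\le j}\Big(|\tau|+\frac{|e_i-c_i|}{|c_i|}\Big)\le CN^{\Gamma+1+C_0}|\tau D_{j-1}|\le CN^{-2}.$$
This gives the second bound. It also shows that the partial products of the $f'(x_i)/f'(c_i)$ lie in $[\frac12,2]$. Hence $|e_{j+1}-c_{j+1}|\le2\sup|\partial_tf_t|\,|\tau D_j|\sum_i|D_i|^{-1}$, which closes the induction. ∎

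## 7 Theorem (response formula).

*For each $\epsilon>0$, uniformly for $t_0,t\in\mathcal G_\Gamma$ with $\tau=t-t_0$ small,*
$$R(t)-R(t_0)=\kappa\,\big[W(c_1+J\tau)-W(c_1)\big]+O(|\tau|^{1-\epsilon}).$$

Take $N=\lceil C\log(1/|\tau|)\rceil$, with $C$ so large that the terms $\theta^N$ below are at most $\tau^2$. Put
$$U_N=\sum_{n<N}\bar A\circ f^n,\qquad W_N^\sigma(u)=\int U_N\psi_u^\sigma,\qquad\Delta^\sigma(u,u')=W_N^\sigma(u)-W_N^\sigma(u').$$
Then $U_N\preceq1$ and $\Delta^\sigma(u,u')\preceq|u-u'|^{1/2}$, and $W_N^-=W+O(\tau^2)$ by (6). A superscript $g$ marks objects attached to $g$.

(Reduction to spikes)

We have $g=H\circ f$ with $H=H_tH_{t_0}^{-1}$, so $\mathcal L\rho^g=H^{-1}_*\rho^g$. The operator $H_*^{-1}$ changes a function of bounded variation by $O(\tau)$ in $L^1$. It sends $\psi_u^\sigma$ to $\psi^\sigma_{H^{-1}u}+O_{L^1}(\tau)$. Since $H^{-1}e_k=fe_{k-1}$, formula (5) for $g$ gives
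$$\rho^g-\mathcal L\rho^g=\kappa^g\sum_{k\ge1}|E_{k-1}|^{-1/2}\big(\psi_{e_k}^{\sigma_k^g}-\psi_{fe_{k-1}}^{\sigma_k^g}\big)+O_{L^1}(\tau).\tag{7}$$
Also $R(t)-R(t_0)=\int U_N(\rho^g-\mathcal L\rho^g)+\int\bar A\,\mathcal L^N\rho^g$, and the last term is $O(\tau^2)$. Therefore
$$R(t)-R(t_0)=\kappa^g\sum_{k\ge1}|E_{k-1}|^{-1/2}\Delta^{\sigma_k^g}(e_k,fe_{k-1})+O(N\tau).\tag{8}$$

Let $k_0$ be the first $k$ with $|\tau D_k|>N^{-C_1}$. By (a) we may assume $k_0\le N$, so Lemma 6 applies with $k=k_0$. Lemma 2, for $f$ and for $g$, gives $|D_k|^{-1},|E_k|^{-1}\preceq|\tau|$ for $k_0\le k\le N$. With (a) for $k>N$, we get
$$\sum_{k\ge k_0}|D_k|^{-1}\preceq|\tau|,\qquad\sum_{k\ge k_0}|E_k|^{-1/2}\preceq|\tau|^{1/2}.\tag{9}$$
Since $|e_k-fe_{k-1}|\le C|\tau|$, the terms $k>k_0$ of (8) contribute $\preceq|\tau|$. For $k\le k_0$ we have $\sigma_k^g=\sigma_k$.

(One step of the dynamics)

Let $u,u'$ be within $r_0$ of the core, on the same side of $0$, and at distance at least $N^{-C}$ from $0$. Put $\sigma'=\sigma\operatorname{sgn}f'(u)$. We claim that
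$$\Delta^\sigma(u,u')-|f'(u)|^{-1/2}\Delta^{\sigma'}(fu,fu')\preceq|u-u'|+\tau^2.\tag{10}$$
Indeed $W_N^\sigma(u)=\int\bar A\psi_u^\sigma+\int U_N\mathcal L\psi_u^\sigma+O(\tau^2)$, and the first integral is Lipschitz in $u$. So it suffices to show that $\mathcal L\psi_u^\sigma-|f'(u)|^{-1/2}\psi_{fu}^{\sigma'}$ has a $u$-derivative of $L^1$ norm $\preceq1$.

Work near a given $u_0$, with a cutoff $\eta$ equal to 1 on $B(u_0,|u_0|/4)$ and supported in $B(u_0,|u_0|/2)$. The part $(1-\eta)\psi_u^\sigma$ has the required bound, and $\mathcal L$ does not increase $L^1$ norms. The other part has image
$$b(u,x)\,\big(\sigma'(x-fu)\big)_+^{-1/2},\qquad\|b\|_{C^2}\preceq1,\qquad b(u,fu)=|f'(u)|^{-1/2}.$$
Subtracting the spike leaves $(\sigma'(x-fu))_+^{1/2}$ times a function of $C^1$ norm $\preceq1$. This proves (10).

(Pulling back to the critical value)

Put $y_0=c_1$ and $y_k=\varphi_ke_k$ for $1\le k\le k_0$. Then $\varphi_k(fe_{k-1})=y_{k-1}$. By Lemmas 3 and 6, on the segment from $fe_{k-1}$ to $e_k$ both $\varphi_k'D_{k-1}$ and $\varphi_k'E_{k-1}$ equal $1+O(N^C|\tau D_{k-1}|)$. Also $e_k-fe_{k-1}=\tau v(c_{k-1})+O(N^C\tau^2|D_{k-1}|)$. Hence
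$$y_k-y_{k-1}=\tau\,v(c_{k-1})/D_{k-1}+O(N^C\tau^2).$$
Summing and using (9) gives $y_{k_0}=c_1+J\tau+O(N^C\tau^2)$.

Now apply (10) to the pairs $f^jy_k,f^jy_{k-1}$ for $0\le j<k-1$. These are at distance at most $C|\tau D_j/D_{k-1}|$ from each other, so
$$\Delta^-(y_k,y_{k-1})=|\varphi_k'(e_k)|^{1/2}\Delta^{\sigma_k}(e_k,fe_{k-1})+O(N^C\tau).$$
Replacing $|\varphi_k'(e_k)|^{1/2}$ by $|E_{k-1}|^{-1/2}$ costs $\preceq|D_{k-1}|^{-1/2}|\tau D_{k-1}|\,|\tau|^{1/2}\le|\tau|$. The sum in (8) therefore telescopes:
$$R(t)-R(t_0)=\kappa^g\Delta^-(y_{k_0},c_1)+O(N^C\tau)=\kappa^g\Delta^-(c_1+J\tau,c_1)+O(N^C\tau).$$

Finally, (7) gives $\|\rho^g-\mathcal L\rho^g\|_1\le C|\tau|^{1/2}$, and then (6) gives $\|\rho^g-\rho\|_1\preceq|\tau|^{1/2}$. By (4), and (2) with $m$ large, $\kappa^g-\kappa=O(|\tau|^{(1-\epsilon)/2})$. Since $\Delta^-(c_1+J\tau,c_1)\preceq|\tau|^{1/2}$, the theorem follows. ∎

## 8 Theorem (exact modulus of continuity).

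*(i) For all distinct $t_0,t\in\mathcal G_\Gamma$,*
$$|R(t)-R(t_0)|\le C\,\|A\|_{\rm Lip}\,|t-t_0|^{1/2}\,\Omega(|t-t_0|).$$

*(ii) For Lebesgue almost every transversal $t_0\in\mathcal G$, the following holds for every Lipschitz $A$. If $A$ has average $R(t_0)$ on every periodic orbit of $f_{t_0}$, then $R(t)-R(t_0)=O(|t-t_0|)$. Otherwise*
$$\limsup_{K\ni t\to t_0}\ \frac{|R(t)-R(t_0)|}{|t-t_0|^{1/2}\,\Omega(|t-t_0|)}>0$$
*for every measurable set $K\subset\mathcal G$ having $t_0$ as a density point.*

The proof occupies Sections 9–12. We shall use that $\Omega$ is nonincreasing and that $\Omega(\delta\delta')\le2\max(\Omega(\delta),\Omega(\delta'))$ for small $\delta,\delta'$.

## 9 Proposition (upper bound).

*If $h$ is supported in $I\cap B(c_1,\delta)$ and $\int h=0$, then $|U(h)|\le C\delta^{1/2}\Omega(\delta)\|h\|_*$. Consequently, for $0<|s|\le2r_0$,*
$$|W(c_1+s)-W(c_1)|\le C|s|^{1/2}\Omega(|s|).\tag{11}$$

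We may assume that $\delta$ is small and $\|h\|_*=\delta^{-1/2}$, so that $\|h\|_1\le1$. Put $T_j=f^jB(c_1,\delta)$ and $d_j=\operatorname{dist}(T_j,0)$. Let $n$ be the first time with $|T_n|\ge1/\Gamma$. By (b), $n\le C\log(1/\delta)$ and
$$e^{-C(n-j+1)}\le|T_j|\le C\theta^{n-j}\qquad(j\le n).\tag{12}$$
Since $\int h=0$, the terms $j\le n$ of $U(h)$ contribute at most $\sum|T_j|\le C$.

(Counting critical times)

Call $j<n$ *critical* if $d_j\le(n-j)^2|T_j|$. List the critical times as $j_1<j_2<\cdots$. Add $j_0=-1$ at the beginning of the list and $n$ at the end, and put $m_i=n-j_i$. We claim that $m_{i+1}\le C\log m_i$ when $m_i$ is large.

Write $j=j_i$ and $m=m_i$. Then $T_{j+1}\subset B(c_1,\delta')$ with $\delta'=Cm^2|T_{j+1}|$. [This is clear for $i=0$. Otherwise $|T_{j+1}|\ge C^{-1}|T_j|(|T_j|+d_j)$, while $T_{j+1}$ is within $C(|T_j|+d_j)^2$ of $c_1$.]

Let $k\ge0$ be the first index with $\delta'|D_k|>m^{-C_1}$. If $k\ge1$, Lemma 2 with $N=m$ gives, for $l\le\min(k,m-1)$,
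$$\tfrac12|D_l||T_{j+1}|\le|T_{j+1+l}|\le Cm^{-C_1},\qquad d_{j+1+l}\ge C^{-1}m^{-\Gamma}.$$
So no time strictly between $j$ and $j+1+k$ is critical. If $j+1+k\ge n$, then $m_{i+1}=0$. Otherwise $|T_{j+1+k}|\ge C^{-1}m^{-C_1-2}$, and (12) gives $n-j-1-k\le C\log m$. This proves the claim.

Let $M=C+\log^*(1/\delta)$ with $C$ large, and let $i$ be the first index with $m_i\le M$. After dividing the $m_l$ by a suitable constant, the claim says that each step before $i$ lowers $\log^*$ by at least 1. Thus $i\le\log^*n-\log^*M+C$, and
$$2^i+M\le C\Omega(\delta).\tag{13}$$

(Transporting the variation)

Fix $\epsilon\le\frac12$. Mollifying at scale $\epsilon^2\delta$ and restricting to $T_0$ gives $h_0$ with $\|h-h_0\|_1\le\epsilon$ and $|T_0|\operatorname{Var}h_0\le C/\epsilon$. We define $h_j$, supported in $T_j$, by induction, and put $V_j=1+|T_j|\operatorname{Var}h_j$.

At a noncritical time let $h_{j+1}=\mathcal Lh_j$. Since $\log|f'|$ has variation at most $C(n-j)^{-2}$ on $T_j$, we get $V_{j+1}\le(1+C(n-j)^{-2})V_j$.

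At the time $j=j_\nu$, first set $h_j$ equal to zero on $B(0,\eta|T_j|)$, where $\eta=2^{-\nu}\epsilon/V_j$, and then apply $\mathcal L$. The mass removed is at most $2^{-\nu}\epsilon$. Moreover
$$\operatorname{Var}h_{j+1}\le\frac{C\operatorname{Var}h_j}{\max(\eta|T_j|,d_j)},\qquad|T_{j+1}|\le C|T_j|(|T_j|+d_j),$$
so $V_{j+1}\le C2^\nu V_j^2/\epsilon$.

It follows that $\log V_{j_i}\le C2^i\log(1/\epsilon)$. With (12) and (13), writing $\Omega=\Omega(\delta)$,
$$\|\mathcal L^{j_i}h-h_{j_i}\|_1\le2\epsilon,\qquad\operatorname{Var}h_{j_i}\le\epsilon^{-C\Omega}.$$
By (6), the term of order $j_i+k$ in $U(h)$ is at most $C\epsilon+C\theta^k\epsilon^{-C\Omega}$. For $k\ge C'\Omega$, with $C'$ large, take $\epsilon=e^{-k/(C'\Omega)}$. The term is then at most $Ce^{-k/(C'\Omega)}$. The other terms are bounded, so $|U(h)|\le C\Omega$.

To deduce (11), write $\psi^-_{c_1+s}-\psi^-_{c_1}=G'$ with $G=-\int_0^s\psi^-_{c_1+s'}\,ds'$. For $|x-c_1|\ge2|s|$ we have $|G^{(m)}(x)|\le C|s||x-c_1|^{-m-1/2}$. Take a smooth dyadic partition of unity $(\eta_j)$, with $\eta_0$ supported in $B(c_1,4|s|)$ and $\eta_j$ supported where $2^j|s|\le|x-c_1|\le2^{j+2}|s|$. Each $(\eta_jG)'$ has mean zero and satisfies $\|(\eta_jG)'\|_*\le C2^{-j}$. So it contributes at most $C2^{-j/2}|s|^{1/2}\Omega(|s|)$. ∎

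Theorem 7 and (11) prove Theorem 8(i).

## 10 Lemma (density of the critical orbit).

*For almost every transversal $t_0\in\mathcal G$ and all small $\epsilon$, the set $\{c_k:1\le k\le\epsilon^{-17}\}$ is $\epsilon$-dense in the core.*

It suffices to treat the set $\mathcal G'$ of $t_0\in\mathcal G_\Gamma$ with $|J|\ge1/\Gamma$, at distance at least $1/\Gamma$ from the ends of the parameter interval. Let $N$ be large and $t_0\in\mathcal G'$. Put $\Lambda=B(t_0,N^{-C_0-C_1}/|D_{N-1}|)$. For $t\in\Lambda$, Lemmas 2 and 6 give
$$\partial_te_N=E_{N-1}\sum_{j<N}\frac{(\partial_tf_t)(e_j)}{E_j}=D_{N-1}\,(J+o(1)),$$
uniformly as $N\to\infty$. So $t\mapsto e_N$ maps $\Lambda$, with distortion at most 2, onto an interval $Y$ of length at least $N^{-C}$. By (6), after $C\log N$ iterations of $f$ the uniform density on $Y$ is within $1/N$ of $\rho$ in $L^1$.

Put $\epsilon=N^{-1/16}$ and $n=\lceil N^{1/2}\rceil$. Let $\zeta$ be a tent function of height 1 and radius $\epsilon$, centered in the core. By (c) and (d), the sum $\sum_{i<n}\zeta\circ f^i$ has $\rho$-mean at least $n\epsilon/C$ and variance at most $Cn/\epsilon$. So it vanishes with probability at most $C/(n\epsilon^3)$. Apply this to $C/\epsilon$ tents with $\epsilon$-dense centers. Outside a part of $Y$ of relative measure $CN^{-1/4}$, the first $2n$ iterates under $f$ are then $2\epsilon$-dense in the core.

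For $t\in\Lambda$ and $i\le2n$ we have $|e_{N+i}-f^ie_N|\le e^{Cn}|\tau|$, which is exponentially small in $N$. Thus, outside a part of $\Lambda$ of relative measure $CN^{-1/4}$, the points $e_1,\dots,e_{2N}$ are $4\epsilon$-dense in the core of $g$.

Cover $\mathcal G'$ by intervals $\Lambda$ with bounded overlap. The exceptional parameters in $\mathcal G'$ then have measure at most $CN^{-1/4}$. The Borel–Cantelli lemma along $N=2^\nu$ concludes the proof. ∎

## 11 Proposition (lower bound).

*Suppose that $f$ satisfies the conclusion of Lemma 10, and that $\bar A$ has nonzero sum on some periodic orbit. For a function $h$ write $h_\delta(x)=\delta^{-1}h((x-c_1)/\delta)$. Then there is a smooth $h$, supported in $[-1,1]$ and with $\int h=0$, such that*
$$\limsup_{\delta\to0}|U(h_\delta)|/\Omega(\delta)>0.$$

In this proof constants may also depend on $f$, $A$ and the periodic orbit. Fix a smooth probability density $\zeta$ supported in $[-1,1]$, and put $w(\ell)=U(\zeta_{e^{-\ell}})$.

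(Visits)

Call $(k,\epsilon)$ a *visit* to a point $q$ of the core if $k\le\epsilon^{-17}$, $|c_k-q|\le\epsilon$, and $f^{k-1}$ has an inverse branch on $B(q,\epsilon^{1/2})$ sending $c_k$ to $c_1$.

For small $\epsilon$, Lemma 10 gives a $k$ satisfying the first two conditions. If the third fails, the pullback of $B(q,\epsilon^{1/2})$ containing some $c_j$, with $1\le j<k$, also contains $0$. Then $|c_{k-j}-q|\le\epsilon^{1/2}$, and
$$(2k)^{-\Gamma}\le|c_j|\le\Gamma e^{-(k-j)/\Gamma},$$
so that $k-j\le C\log(1/\epsilon)$. For $q=0$ this contradicts (a). For other $q$, Lemma 2 shows that $(k-j,\epsilon^{1/2})$ is a visit.

Thus $0$ has a visit at every small scale $\epsilon$, and $k\ge\frac12\epsilon^{-1/\Gamma}$ by (a). Every $q$ has a visit at scale $\epsilon$ or $\epsilon^{1/2}$.

Let $(k,\epsilon)$ be a visit to $q$, and let $\epsilon\le\delta\le\epsilon^{2/3}$. By Lemma 3, $h_1=\mathcal L^{k-1}\zeta_{\delta/|D_{k-1}|}$ is a probability density supported in $B(q,C\delta)$, with $|h_1'|\le C\delta^{-2}$. By (b), the successive supports up to time $k-1$ have bounded total length. Hence
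$$w\big(\log(1/\delta)+\log|D_{k-1}|\big)=\Sigma+U(h_1)+O(1),\tag{14}$$
where $\Sigma=\sum_{j=1}^{k-1}\bar A(c_j)$ does not depend on $\delta$.

Let $q$ be on the given periodic orbit, which is repelling by (b). Iterate $h_1$ along the orbit until its support has a fixed small size. The distortion is bounded, so
$$U(h_1)=\alpha\log(1/\delta)+O(1).\tag{15}$$
Here $\alpha\neq0$ is the sum of $\bar A$ over the orbit, divided by the sum of $\log|f'|$.

Let instead $q=0$. Then $\mathcal Lh_1$ is supported where $0<y=c_1-x<C\delta^2$. There it is at most $C\delta^{-1}y^{-1/2}$, and its derivative is at most $C\delta^{-1}y^{-3/2}$ in absolute value. So $\|\mathcal Lh_1\|_*\le C/\delta$. Proposition 9, applied to $\mathcal Lh_1-\zeta_{\delta^2}$, gives
$$U(h_1)=w\big(2\log(1/\delta)\big)+O(\Omega(\delta^2)).\tag{16}$$

(A first window)

Let $L$ be large. Take a visit to the periodic point with $\epsilon=e^{-8L}$ or $e^{-4L}$. Use (14) and (15) with $\delta=\epsilon e^L$ and with $\delta=\epsilon$. This gives $\ell_0$ with
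$$2L\le\ell_0\le e^{CL},\qquad w(\ell_0+L)-w(\ell_0)=\alpha L+O(1).$$

(Compression)

Let $\ell$ be large and $0<\lambda\le\ell/2$. Take a visit to $0$ with $\epsilon=e^{-(\ell+\lambda)/2}$. Use (14) and (16) with $\delta=e^{-\ell/2}$ and with $\delta=\epsilon$. For $\ell'=\ell/2+\log|D_{k-1}|$ we obtain
$$w(\ell'+\lambda/2)-w(\ell')=w(\ell+\lambda)-w(\ell)+O(\Omega(e^{-\ell})),\qquad e^{\ell/C}\le\ell'\le e^{C\ell}.$$
The bounds on $\ell'$ come from (a) and the bounds on $k$. The same increment of $w$ thus reappears in a window of half the length.

(Iteration)

Fix $L_0$, let $m$ be large compared with $L_0$, and take $L=2^mL_0$. Compressing $m$ times gives $\ell_1,\dots,\ell_m$ with
$$w(\ell_m+L_0)-w(\ell_m)=\alpha2^mL_0+O\Big(\sum_{i<m}\Omega(e^{-\ell_i})\Big).$$
The bounds on $\ell'$ imply $\log^*\ell_i=\log^*\ell_0+i+O(1)$, uniformly in $i$. [For a large constant $C'$, the sequence $C'\ell_i$ grows at most as fast as iterates of $\exp$, and $\ell_i/C'$ at least as fast.] Also $\log^*\ell_0=\log^*m+O(1)$.

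Hence $\Omega(e^{-\ell_i})\le C2^{i+\log^*m}$ for all $i$, and $\Omega(e^{-\ell_i})$ is comparable to $2^i$ for $m/2\le i\le m$. The error above is therefore at most $C2^m$, with $C$ independent of $L_0$. Choose $L_0$ so that $|\alpha|L_0\ge C+1$. Then
$$|w(\ell_m+L_0)-w(\ell_m)|\ge2^m\ge C^{-1}\Omega(e^{-\ell_m}).$$
The proposition follows, with $h(y)=e^{L_0}\zeta(e^{L_0}y)-\zeta(y)$. ∎

## 12 Proof of Theorem 8(ii).

Almost every transversal $t_0\in\mathcal G$ is a density point of some $\mathcal G_\Gamma$ containing it, and satisfies Lemma 10. Fix such a $t_0$.

(Some periodic sum is nonzero)

Suppose that the $\limsup$ vanishes for some $K$. Apply Theorem 7 on $K\cap\mathcal G_\Gamma$. Since $\kappa J\ne0$,
$$W(c_1+s)-W(c_1)=o\big(|s|^{1/2}\Omega(|s|)\big)\tag{17}$$
as $s\to0$ in a set having $0$ as a density point.

We recover $U$ from $W$ by Abel inversion [which is applied to spikes in [5]]. Put $\psi=\psi_0^-$. Then $(\psi*\psi)'$ is $-\pi$ times the Dirac mass at $0$, plus a smooth function with compact support. Take $h$ from Proposition 11 and put $\gamma=-\pi^{-1}(h_\delta)'*\psi$. Then $\gamma*\psi-h_\delta$ is bounded in $C^1$, and $\int\gamma=0$. So
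$$U(h_\delta)=\int\gamma(c_1+s)\,\big[W(c_1+s)-W(c_1)\big]\,ds+O(1).$$

Since $\int h=0$, we have $|\gamma(c_1+\delta y)|\le C\delta^{-3/2}(1+|y|)^{-5/2}$. Change variables to $s=\delta y$ and divide by $\Omega(\delta)$. By (11) the integrand is at most $C(1+|y|)^{-2}$, and by (17) it tends to $0$ in measure. Hence $U(h_\delta)/\Omega(\delta)\to0$, which contradicts Proposition 11.

(All periodic sums vanish)

We use a classical argument of Livšic type. Let $q$ be the fixed point in $(0,c_1)$. Let $\varphi$ be the inverse branch fixing $q$, on a small open interval $Y$ with $\varphi Y\subset Y$. By mixing, $f^nY$ is the whole core for some $n\ge2$. For the same reason the set $P$ of points of the core that land on $q$ is dense. Put
$$\Phi(x)=\sum_{j\ge0}\bar A(f^jx)\qquad(x\in P),$$
which is a finite sum because $\bar A(q)=0$.

Let $x\in P\cap Y$ and $f^lx=q$. The critical orbit is infinite, so $f^l$ has a local inverse $\varphi_x$ sending $q$ to $x$. For large $m$ the map $\varphi_x\varphi^m$ has a fixed point $x_m$, which is periodic for $f$, and $x_m\to x$. The sum of $\bar A$ on its orbit vanishes. In the limit, $\Phi(x)=-\sum_{j\ge1}\bar A(\varphi^jx)$. So $\Phi$ is Lipschitz on $P\cap Y$.

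The relation $\Phi=\Phi\circ f^n+\sum_{j<n}\bar A\circ f^j$ now shows that $\Phi$ is Lipschitz near each point of the core other than $c_1,\dots,c_n$. Since $f^n$ maps these points outside $\{c_1,\dots,c_n\}$, the same relation shows that $\Phi$ is Lipschitz near them as well.

Thus $\Phi$ extends to a Lipschitz function on $I$, with $\bar A=\Phi-\Phi\circ f$ on the core. The core of $g$ is within $O(\tau)$ of that of $f$. Therefore
$$R(t)-R(t_0)=\int(\Phi\circ g-\Phi\circ f)\,\rho^g+O(\tau)=O(\tau).\qquad∎$$

## 13 Corollary (the quadratic family).

*Let $f_t(x)=t-x^2$. Let $\mathcal S$ be the set of $t\in[-\frac14,2]$ for which $f_t$ has an a.c.i.m. $\mu_t$, and put $R(t)=\int A\,d\mu_t$ with $A$ Lipschitz.*

*(i) Up to a null set, $\mathcal S$ is a countable union of compact sets, on each of which $R$ has modulus of continuity $O(\delta^{1/2}\Omega(\delta))$.*

*(ii) The alternative of Theorem 8(ii) holds at almost every $t_0\in\mathcal S$, for sets $K\subset\mathcal S$ and with periodic orbits taken in the support of $\mu_{t_0}$.*

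*(iii) For $A(x)=x$ the second case holds almost everywhere in $\mathcal S$. So if $K\subset\mathcal S$ has positive measure, then $R|K$ is not $\frac12$-Hölder, and it is differentiable at almost no point of $K$.*

By Theorems A and B of [1], almost every $t_0\in\mathcal S$ satisfies (a) for some $\Gamma$. We discard the countably many parameters with a finite critical orbit. The map $f_{t_0}$ is then at most finitely renormalizable. Let $p\ge1$ be the period of its deepest renormalization. Let $F_t$ be $f_t^p$ near $0$, conjugated by $x\mapsto-x$ if necessary so that $0$ is a maximum.

The map $F=F_{t_0}$ is topologically mixing on its core (see [9]), satisfies (a) for some $\Gamma$, and has $F^20<F^30$. Take $I=[F^20-\epsilon',F0+\epsilon]$ with $\epsilon\ll\epsilon'\ll1$. For $t$ near $t_0$, the family $F_t$ is as in Section 1, with $f_*(x)=-x^2$. Countably many such families suffice.

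The sum $J$ for $F_t$ is $\pm D_{p-1}\sum_nD_n^{-1}$, where the $D_n$ refer to $f_{t_0}$. It is nonzero by Levin's theorem [7], according to which $\sum D_n^{-1}\ne0$ for a quadratic polynomial with $\sum|D_n|^{-1}<\infty$.

Finally, $R(t)$ is the average of $p^{-1}\sum_{j<p}A\circ f_t^j$ for the a.c.i.m. of $F_t$. Freezing $t=t_0$ in this observable costs $O(t-t_0)$. So Theorem 8 gives (i) and (ii).

For (iii), take the fixed point of $F$ in its core, and a periodic orbit of $F$ that visits the other side of $0$. They give two repelling orbits of $f_{t_0}$ on which $\operatorname{sgn}x$ has different averages. By the monotonicity theorem for the quadratic family [10], such orbits persist and remain repelling as $t$ increases. They therefore continue analytically, with the same signs, to all $t>t_0$. As $t\to\infty$ their points are $\pm\sqrt t+O(1)$, so the two averages of $x$ are distinct analytic functions of $t$. There are countably many such pairs of orbits. Hence the first case occurs for at most countably many of the parameters considered. ∎

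## 14 Discussion.

The exceptional case in Theorem 8(ii) does occur. In the quadratic family $A(x)=x+x^2$ equals $t+x-f_t(x)$, so that $R(t)=t$.

The factor $\Omega$ is due to recurrence. If $\inf_{n\ge1}|c_n|>0$, then (12) shows that $n-j$ is bounded at every critical time $j$ in Section 9. We may then take $M$ constant, and we obtain $R(t)-R(t_0)=O(|t-t_0|^{1/2})$ for $t\in\mathcal G_\Gamma$. This is the bound suggested in [15] for Misiurewicz maps. Our lower bound is an almost everywhere statement. It does not cover the Misiurewicz parameters, which form a null set.

For a horizontal family, that is, when $J=0$, Theorem 7 gives $R(t)-R(t_0)=O(|t-t_0|^{1-\epsilon})$ on $\mathcal G_\Gamma$. It was conjectured (see Section 20 of [15], and the questions in the introduction of [4]) that $R$ is then differentiable in the sense of Whitney. This fails at typical maps. Let $t_0$ and $A$ be in the second case of Theorem 8(ii), and consider
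$$g_s(x)=f_{t_0\pm s^2}(x-s)+s.$$
At $s=0$ this curve is tangent to the curve of translates of $f_{t_0}$, which lies in one conjugacy class. The average of $A$ for $g_s$ is $R(t_0\pm s^2)+O(s)$. For at least one choice of the sign, its difference quotients at $s=0$ reach size $C^{-1}\Omega(s^2)$ on every set having $0$ as a density point. They are therefore unbounded.
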